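\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\tE}{\widetilde{\mathcal{E}}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\te}{\widetilde{\epsilon}}
\newcommand{\tz}{\widetilde{\zeta}}
\newcommand{\tl}{\widetilde{\lambda}}

\begin{document}
\title[Almost sure log-log blowup]{Almost sure log-log blowup for the mass critical nonlinear Schr\"odinger equation with additive noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the focusing cubic Schr\"odinger equation on $\R^2$, forced by a noise which is white in time, smooth in space, and arbitrarily weak. We prove that for every $H^1$ datum, almost surely, any singularity whose mass is close to that of the ground state follows the log-log dynamics. No assumption is made on the size, the shape or the energy of the datum. In particular, in this class, blowup at the pseudoconformal rate or faster has probability zero.
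\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results and background}
We study the equation
\begin{equation}\label{snls}
iu_t+\Delta u+|u|^2u=\partial_tW,\qquad u(0)=u_0\in H^1(\R^2),
\end{equation}
where $W$ is a Wiener process with smooth values. A model case is $W=\varepsilon\langle x\rangle^{-2}B(t)$, with one complex Brownian motion $B$ and any $\varepsilon>0$. When $W=0$, the mass, momentum and energy
\[
M(u)=\int|u|^2,\qquad P(u)=\Im\int\bar u\nabla u,\qquad E(u)=\int\tfrac12|\nabla u|^2-\tfrac14|u|^4
\]
are conserved. Blowup then requires at least the mass of the ground state $Q$, the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$.

\begin{definition}[Log-log blowup dynamics]\label{loglog}
A solution blowing up at time $T$ follows the log-log dynamics if there are $\lambda(t),x(t),\gamma(t)$ such that, as $t\uparrow T$, the point $x(t)$ converges,
\[
e^{-i\gamma}\lambda\,u(t,x(t)+\lambda\,\cdot)\to Q\ \text{ in }\dot H^1\cap L^2_{loc},
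\qquad\text{and}\qquad
\lambda(t)\sim\sqrt{\frac{T-t}{\log|\log(T-t)|}}.
\]
\end{definition}

For $W=0$ and mass slightly above $M(Q)$, a singularity either follows the log-log dynamics or satisfies $\|\nabla u(t)\|_2\gtrsim(T-t)^{-1}$ \cite{MR06,R}. The second alternative does occur \cite{BW}. The log-log regime is open in $H^1$, and it is expected to be the only one seen by a typical solution. Openness does not give this, because it says nothing about data outside the regime. We prove that it holds with probability one as soon as the equation is randomly forced. The precise statement is Theorem \ref{main}.

\begin{thm}\label{informal}
For every $u_0\in H^1(\R^2)$, almost surely, if the solution of \eqref{snls} blows up and the mass entering the singularity is close to $M(Q)$, then it follows the log-log dynamics.
\end{thm}

\begin{rem}
The hypothesis holds whenever the total mass at the blowup time is below $M(Q)+\alpha^*$, for a universal $\alpha^*>0$. Only the mass in the singularity is restricted, however, and the total mass may be arbitrarily large.
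\end{rem}

\begin{rem}
The noise is essential. We do not prove that log-log blowup is generic among initial data for the unforced equation, and we do not treat singularities of larger mass. Like the deterministic theory, the proof uses the spectral property of \cite{FMR}, whose verification in dimension two is numerically assisted.
\end{rem}

\subsection{Comparison with previous results}
\subsubsection{Log-log blowup in $H^1$}
The regime was analyzed by Merle and Rapha\"el \cite{MR05,MR03,MR04,MR06}. Rapha\"el \cite{R} proved its stability by comparing $b^2$ with $\lambda^2E$, where $b\approx-\lambda\lambda_t$. Merle, Rapha\"el and Szeftel \cite{MRS} proved that Bourgain--Wang solutions, which have a smooth and flat radiation profile, are unstable. To our knowledge there is no such result for an arbitrary solution in the fast regime; see the survey \cite{MMRS}. For recent bounds on the blowup rate with large data, see \cite{KK}.

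\subsubsection{Rough and random data}
Colliander and Rapha\"el \cite{CR} proved stability in $H^s$, $s>0$, and this was extended to higher dimensions in \cite{SZ,MMSZ}. Fan and Mendelson \cite{FM} showed that well-prepared log-log data survive randomized $L^2$ perturbations with high probability. These works start inside the log-log regime and show that a perturbation does no harm. Here the solution is arbitrary, and the randomness is what brings it into the regime.

\subsubsection{Stochastic equations}
The Cauchy theory of \eqref{snls}, and the first results on blowup with positive probability, are due to de Bouard and Debussche \cite{dBD03,dBD02}. With multiplicative noise, log-log solutions were constructed from prepared data in \cite{FSZ}, and pseudoconformal solutions from data depending on the noise in \cite{RSZ}. Simulations in one dimension \cite{MRY} suggest that noisy solutions which blow up do so at the log-log rate. We know of no earlier theorem which determines the blowup law almost surely.

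\subsection{An overview of the proof}
Suppose that $u$ contains a bubble of width $\lambda$. The energy is then, up to a bounded error, a Brownian motion run at speed about $\lambda^{-2}$. Let $p\approx-\lambda_t$ be the speed of the collapse, and $\sigma$ the Brownian clock. In the time $d\theta=dt/\lambda$, the local virial estimate leads roughly to
\[
p'\gtrsim p^2-E,\qquad (\log\lambda^{-1})'\approx p,\qquad \sigma'\approx\lambda^{-1},\qquad E\approx\beta(\sigma),
\]
with $\beta$ a Brownian motion. If $p^2$ ever dominates the future values of $E$, the solution is trapped. If this never happens, the collapse is so slow that $\lambda^{-1}\lesssim\sigma^{5/4}$. At that rate a negative excursion of $\beta$ of depth $K\sqrt\sigma$, with $K$ large, lasts long enough to trap the solution after all. Such excursions occur infinitely often.

The estimates of Sections \ref{virial} and \ref{law} adapt those of \cite{MR05,MR06,R} to a forced and localized setting. We prove them in full because the energy is unbounded here. The main new step is Section \ref{trap}.

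\subsection{Organization of the paper}
Section \ref{prelim} collects known facts. Section \ref{setup} states the theorem and the bootstrap lemma. Section \ref{virial} derives the system above, Section \ref{trap} analyzes it, and Section \ref{law} obtains the log-log law.

\subsection{Notation}
We write $(f,g)=\Re\int f\bar g$, $\Lambda=1+y\cdot\nabla$, $f=f_1+if_2$, and $z_\pm=\max(\pm z,0)$. Constants $c,C$ are universal. Starred constants and the symbols $\lesssim_*$, $O_*$ may also depend on the noise and on the sample path, but not on time or on the parameters $R,K$ below. We set
\[
\EE(\phi)=\int|\nabla\phi|^2+|\phi|^2e^{-|y|}.
\]
By Poincar\'e's inequality, $\|e^{-c|y|}\phi\|_{q}^2\lesssim_{c,q}\EE(\phi)$ for $q<\infty$, and $\int_{|y|\le A}|\phi|^2\lesssim A^3\EE(\phi)$ for $A\ge1$. We fix universal constants in the order
\[
1\gg a\gg\eta\gg\delta\gg\alpha^*>0,
\]
and $o(1)$ denotes a quantity which is uniformly small when $\delta$ is small.

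\section{Preliminaries}\label{prelim}

\subsection{The noise and the local theory}
Let $B_k$ be independent complex Brownian motions, and $W=\sum_k\varphi_kB_k$ with $\varphi_k=w\psi_k$. We assume
\begin{equation}\label{noise}
\begin{gathered}
0<w\in C^3\cap L^2,\qquad \sup_x|\nabla^jw|/w<\infty\quad(j\le3),\\
\sum_k\|\psi_k\|_{C_b^3}<\infty,\qquad \inf_x\sum_k|\psi_k(x)|^2>0 .
\end{gathered}
\end{equation}
Note that $w$ is bounded. By \cite{dBD03}, \eqref{snls} has a unique adapted maximal solution $u\in C([0,T);H^1)$, it is unbounded in $H^1$ if $T<\infty$, and It\^o's formula applies to $M$ and $E$. Put
\[
L(t)=\|\nabla u(t)\|_2,\qquad q_k=\int(\Delta u+|u|^2u)\bar\varphi_k,\qquad \sigma(t)=\int_0^t\sum_k|q_k|^2 .
\]

\begin{lem}\label{local}
On an extension of the probability space there is a real Brownian motion $\beta$ such that, almost surely on $\{T<\infty\}$:
\begin{enumerate}
\item[(i)] $M(u(t))$ and $E(u(t))-\beta(\sigma(t))$ are bounded on $[0,T)$;
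\item[(ii)] $|\nabla^j(W(t)-W(t'))|\lesssim_*w\,|t-t'|^{9/20}$ for $j\le3$ and $t,t'\le T+1$;
\item[(iii)] $L(t)\to\infty$ as $t\uparrow T$, and for $t$ near $T$ the solution exists with $L(t')\sim_*L(t)$ when $|t'-t|\le c_*L(t)^{-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
The mass has constant drift, and its martingale part has quadratic variation $\lesssim_*M\,dt$. So it does not explode. The energy has drift $O_*(1+M)$, and its martingale part has quadratic variation $\sigma$. The Dambis--Dubins--Schwarz theorem \cite{RY} gives (i). Item (ii) follows by summing the H\"older norms of the $B_k$. For (iii), rescale $u+i(W-W(t))$ by $L(t)$. It solves the cubic equation with a small $H^1$ perturbation, and the deterministic $H^1$ theory applies in both time directions.
\end{proof}

\begin{lem}\label{BM}
Almost surely, for every $K\in\mathbb N$ there are arbitrarily large $R$ such that
\[
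\beta(\tau)\le R+\tau/R\ \text{ for all }\tau\ge0,\qquad \beta(\tau)\le-KR\ \text{ for }R^2\le\tau\le2R^2 .
\]
\end{lem}

\begin{proof}
For $R=1$ this event has positive probability. The scaling $\beta\mapsto\beta(4\,\cdot)/2$ preserves Wiener measure and is ergodic. Hence the event occurs for infinitely many $R=2^n$.
\end{proof}

\subsection{Variational facts}
We use the following two results.
\begin{enumerate}
\item[(V1)] \cite{HK} If $f_n$ is bounded in $L^2$, $\|\nabla f_n\|_2=1$ and $\|f_n\|_4^4\ge2\kappa>0$, then a subsequence of translates has a weak limit of mass at least $\kappa M(Q)$.
\item[(V2)] \cite{MR04,R} If $f\ne0$, $M(f)\le M(Q)+\alpha$ and $E(f)\le\alpha\|\nabla f\|_2^2$, then after scaling, translation and phase rotation $\|f-Q\|_{H^1}\le\delta(\alpha)$, where $\delta(\alpha)\to0$ as $\alpha\to0$.
\end{enumerate}

\subsection{Elliptic objects}
Let $S_b(V)=-\Delta V+V-|V|^2V-ib\Lambda V$. The next statement is extracted from \cite[Proposition 1 and Lemma 2]{MR06}; see also \cite[Section 2.4]{FM} and \cite[Section 1]{SZ}. Our $\eta$ absorbs the small parameters used there, and \eqref{z2} is the product of their weighted bounds for the two profiles.

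\begin{prop}\label{profiles}
For small $|b|$ there are radial functions $Q_b$, of class $C^1$ in $b$, with $Q_0=Q$ and
\[
\|e^{|y|/2}(Q_b-Q)\|_{C^3}+\|e^{|y|/2}(\partial_bQ_b+\tfrac i4|y|^2Q)\|_{C^2}\to0\quad\text{as }b\to0.
\]
For $b\ne0$, the functions $Q_b$ and $\Psi_b:=S_b(Q_b)$ are supported in $|y|\le2/|b|$. There is a radial solution of $\Delta\zeta_b-\zeta_b+ib\Lambda\zeta_b=\Psi_b$ such that $\Gamma=\Gamma_b:=\lim_{|y|\to\infty}|y|^2|\zeta_b|^2$ satisfies $e^{-4/|b|}\le\Gamma\le e^{-3/|b|}$. Moreover,
\begin{gather}
|\Psi_b|\le\Gamma^{1/2-\eta},\qquad|E(Q_b)|\le\Gamma^{1-\eta},\qquad M(Q_b)-M(Q)\sim b^2,\notag\\
\langle y\rangle|\zeta_b|+\langle y\rangle^2|\nabla\zeta_b|+\|\partial_b\zeta_b\|_{C^1}\le\Gamma^{1/2-\eta},\label{z1}\\
(|\zeta_b|+|\nabla\zeta_b|)\sum_{j\le3}|\nabla^jQ_b|\le\Gamma^{1/2+1/25}e^{-|y|/4}.\label{z2}
\end{gather}
\end{prop}

We put $\Gamma_0=0$. Finally, let
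\[
H(\phi)=\int|\nabla\phi|^2+(Q\,y\cdot\nabla Q)(3\phi_1^2+\phi_2^2).
\]
The spectral property \cite{FMR} states that $H(\phi)\ge c\,\EE(\phi)$ when $\phi$ is orthogonal to $Q$, $\Lambda Q$, $y_jQ$, $i\Lambda Q$, $i\Lambda^2Q$ and $i\partial_jQ$. Summing over these functions $g$, we therefore have for every $\phi\in H^1$
\begin{equation}\label{spectral}
H(\phi)\ge c\,\EE(\phi)-C\sum_g(\phi,g)^2 .
\end{equation}

\section{Preparation of the solution and setting up the bootstrap}\label{setup}

\subsection{Statement of the main result}
When $T<\infty$, define the singular mass
\[
\mathfrak m=\lim_{r\to0}\ \limsup_{t\uparrow T}\ \sup_{x_1,x_2\in\R^2}\int_{B(x_1,r)\cup B(x_2,r)}|u(t)|^2 .
\]
Two balls are used so that a second bubble would be counted.

\begin{thm}\label{main}
There is a universal $\alpha^*>0$ with the following property. Let $W$ satisfy \eqref{noise} and let $u_0\in H^1(\R^2)$. Almost surely on the event
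\[
\{T<\infty,\ \mathfrak m<M(Q)+\alpha^*\},
\]
the solution of \eqref{snls} follows the log-log dynamics of Definition \ref{loglog}. The constants in the blowup rate are universal.
\end{thm}

From now on we fix a sample in this event for which Lemmas \ref{local} and \ref{BM} hold. The rest of the argument is deterministic. We work on $[t_0,T)$, with $t_0$ sufficiently close to $T$.

\subsection{Geometric decomposition}
We first remove the roughness in time. Partition $[t_0,T)$ into consecutive intervals $[\tau,\tau+c_*L(\tau)^{-2}]$. Let $\overline W$ be the piecewise linear interpolation of $W$ on this partition, and set $v=u+i(W-\overline W)$. By Lemma \ref{local},
\[
|\nabla^j(v-u)|\lesssim_*wL^{-9/10},\qquad|\partial_t\overline W|\lesssim_*wL^{11/10}.
\]
Consequently
\begin{gather}
|iv_t+\Delta v+|v|^2v|\lesssim_*wL^{11/10}(1+L^{-2}|v|^2),\label{veq}\\
|E(v)-E(u)|\lesssim_*L^{-9/10}\Big(1+\int w|v|^3\Big)\lesssim_*L^{1/10}.\label{Evu}
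\end{gather}
Fix $r>0$ so that, for $t\ge t_0$, the mass of $v(t)$ on any union of two balls of radius $10r$ is at most $M(Q)+\alpha^*$. Let $0\le\chi\le1$ be radial and nonincreasing, equal to $1$ on $|x|\le1$ and to $0$ on $|x|\ge2$, with $\chi$ and $\sqrt{1-\chi^2}$ smooth.

We call $t\ge t_0$ \emph{admissible} if $E(u(t))<\alpha^*L(t)^2$. We do not know in advance that all late times are admissible.

\begin{lem}\label{decomp}
On the set of admissible times there are locally Lipschitz parameters $\lambda,b,\gamma,x(t),\xi$ such that, with $\chi_t=\chi((\cdot-x(t))/r)$ and $y=(x-x(t))/\lambda$,
\[
\chi_tv=\lambda^{-1}e^{i(\gamma+\xi\cdot y)}V(y),\qquad V=Q_b+\epsilon.
\]
Here $|b|+|\xi|+\|\epsilon\|_{H^1}\le\delta$, $\lambda L\sim1$, and
\begin{equation}\label{orth}
(\epsilon,\Lambda Q_b)=(\epsilon,i\Lambda Q_b)=(\epsilon,i\Lambda^2Q_b)=0,\qquad(\epsilon,yQ_b)=(\epsilon,i\nabla Q_b)=0 .
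\end{equation}
Write $\EE=\EE(\epsilon)$, let $\EE_o$ be the value of $\EE$ on the odd part of $\epsilon$, and set
\[
X=\int(1-\chi_t^2)|\nabla v|^2,\quad \KK=\frac{\EE+|\xi|^2}{\lambda^2}+X,\quad \nu=\frac{w(x(t))^2}{\lambda},\quad D=1+\nu^{1/4}.
\]
Then
\begin{gather}
E(V)+c(|\xi|^2+\lambda^2X)\le\lambda^2\big(E(u)+C_*D\big)+o(1)\EE_o+\lambda\EE,\label{energy}\\
c_*\nu/\lambda-C_*(1+\KK)\le\sigma_t\le C_*(\nu/\lambda+1+\KK).\label{clock}
\end{gather}
\end{lem}

\begin{proof}
At an admissible time, \eqref{Evu} gives $E(v)\le2\alpha^*\|\nabla v\|_2^2$. Since $L\to\infty$, (V1) provides a ball $B(x_0,r/10)$ on which $v$ has mass at least $M(Q)-C\alpha^*$.

Center the cutoff $\chi_t$ at any point of $B(x_0,r/5)$, and put $\tilde\chi=(1-\chi_t^2)^{1/2}$. Every square $q$ of diameter $r/2$ meeting the support of $\tilde\chi$ misses $B(x_0,r/10)$. It therefore carries mass at most $C\alpha^*$. Following \cite{OT}, we apply $W^{1,1}(q)\subset L^2(q)$ to $\tilde\chi|v|^2$:
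\[
\int_q\tilde\chi^2|v|^4\lesssim\|v\|_{L^2(q)}^2\big(\|\tilde\chi\nabla v\|_{L^2(q)}^2+r^{-2}\|v\|_{L^2(q)}^2\big).
\]
Summing over a grid and using $1-\chi_t^4\le2\tilde\chi^2$, we get
\begin{equation}\label{loc}
E(\chi_tv)+\tfrac14X\le E(v)+C_*.
\end{equation}
It follows that $\|\nabla(\chi_tv)\|_2\sim L$, and that (V2) applies to $\chi_tv$ with $\alpha=C\alpha^*$.

Pair the tangent directions $\Lambda Q,\nabla Q,iQ,i|y|^2Q,iyQ$ with $\Lambda Q,yQ,i\Lambda^2Q,i\Lambda Q,i\nabla Q$, in this order. The matrix is triangular with nonzero diagonal. The implicit function theorem then gives locally unique parameters satisfying \eqref{orth}. Moving the center of the cutoff changes the pairings only by $O_*(e^{-cr/\lambda})$, so we may take that center to be $x(t)$.

Next write $v=\lambda^{-1}e^{i(\gamma+\xi\cdot y)}Q_b+v^1$. We have $\|\nabla v^1\|_2\lesssim\sqrt\KK+C_*$, and hence $\int|v^1|^3\lesssim_*1+\sqrt\KK$. Therefore
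\[
\int w|v|^3\lesssim_*w(x(t))/\lambda+1+\sqrt\KK .
\]
Since $w(x(t))\lambda^{-1/10}\lesssim_*D$, \eqref{Evu} gives $|E(v)-E(u)|\le C_*D+\lambda\KK$. Also
\[
\lambda^2E(\chi_tv)=E(V)+\xi\cdot P(V)+\tfrac12|\xi|^2M(V).
\]
By \eqref{orth} and parity, $|P(V)|=|P(\epsilon)|\le2\delta\sqrt{\EE_o}$. Together with \eqref{loc}, this proves \eqref{energy}.

Finally, every term of $|v|^2v-|v^1|^2v^1$ contains a factor $Q_b$. Freezing $\varphi_k$ at $x(t)$ in these terms gives
\[
q_k=\lambda^{-1}e^{i\gamma}\bar\varphi_k(x(t))\Big(\int Q^3+o(1)\Big)+O_*\big(\|\psi_k\|_{C_b^3}(1+\sqrt\KK)\big).
\]
Now \eqref{clock} follows from \eqref{noise}.
\end{proof}

\subsection{Bootstrap set-up}
At admissible times define a corrected scale and the speed of collapse by
\[
J=\tfrac12\|yQ_b\|_2^2+(\epsilon,|y|^2Q_b),\qquad\tl=\lambda\,\frac{\sqrt{2J}}{\|yQ\|_2}=(1+o(1))\lambda,\qquad p=\frac b{\tl}.
\]
We use two rescaled times, $ds=dt/\lambda^2$ and $d\theta=\tl\,ds$. A prime denotes $d/d\theta$. We also put $G=E(u)_++D$.

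\begin{lem}[Bootstrap lemma]\label{boot}
There is $K_*\ge1$ with the following property. Suppose that $R\ge1$ and
\begin{equation}\label{envelope}
E(u(t))\le2R+\sigma(t)/R\qquad\text{on }[t_0,T).
\end{equation}
Suppose that at some admissible time $t_1$
\begin{equation}\label{entry}
\sigma(t_1)\le2R^2,\qquad p(t_1)\ge K_*\big(R^{1/2}+(\nu(t_1)/R)^{1/3}\big).
\end{equation}
Then all $t\in[t_1,T)$ are admissible. On this interval $p'\ge\frac58p^2$, and $G/p^{7/5}$ is bounded.
\end{lem}

\begin{prop}\label{enters}
There exist $R\ge1$ and an admissible $t_1$ for which \eqref{envelope} and \eqref{entry} hold.
\end{prop}

\section{Virial estimates}\label{virial}

All times in this section are admissible. By \eqref{veq},
\begin{equation}\label{Veq}
V_s=-iS_b(V)+m_1\Lambda V-im_2V+m_3\cdot\nabla V-i(m_4\cdot y)V-i\mathcal F,
\end{equation}
where
\[
m_1=\frac{\lambda_s}\lambda+b,\quad m_2=\gamma_s-1+|\xi|^2-\xi\cdot\frac{x_s}\lambda,\quad m_3=\frac{x_s}\lambda-2\xi,\quad m_4=\xi_s-\frac{\lambda_s}\lambda\xi .
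\]
On $|y|\le r/\lambda$ we have $|\mathcal F|\lesssim_*\lambda^{19/10}w(x(t)+\lambda y)(1+|V|^2)$. Outside this ball $\mathcal F$ also contains derivatives of the cutoff. Its pairing with an exponentially decaying function is thus $O_*(\lambda^2D+\lambda^{10}|m_3|)$.

\begin{lem}
We have
\begin{gather}
|b_s|+|m|\lesssim\sqrt\EE+\Gamma^{1/2-\eta}+C_*\lambda^2D,\qquad|m_3|+|m_4|\le o(1)\sqrt{\EE_o}+C_*\lambda^2D,\label{mod}\\
|(\log\tl)_s+b|\le\tfrac18|b|+C\EE+C_*\lambda^2D.\label{scale}
\end{gather}
\end{lem}

\begin{proof}
Differentiating \eqref{orth} gives a linear system for $(b_s,m)$. Its matrix is close to the invertible one in Lemma \ref{decomp}, and this yields the first bound.

The two odd conditions in \eqref{orth} involve only the odd part of \eqref{Veq}. The linearization of $S_0$ at $Q$ is $L_+\epsilon_1+iL_-\epsilon_2$, with $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. Since $L_+\nabla Q=0$ and $L_-(yQ)=-2\nabla Q$, the terms linear in $\epsilon$ are $o(1)\sqrt{\EE_o}$ by \eqref{orth}. This gives the second bound.

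For \eqref{scale}, note that $J_s=(V_s,|y|^2Q_b)+b_s(\epsilon,|y|^2\partial_bQ_b)$ and $(\Lambda Q_b,|y|^2Q_b)=-\|yQ_b\|_2^2$. The linearization $S_b'(Q_b)$ is symmetric, and
\[
S_b'(Q_b)(i|y|^2Q_b)=i|y|^2\Psi_b-4i\Lambda Q_b+2b|y|^2Q_b .
\]
Using \eqref{orth} and \eqref{mod}, we obtain
\[
J_s=-2m_1J+O\big(|b|\sqrt\EE+\EE+\Gamma^{1/2-\eta}\big)+O_*(\lambda^2D),
\]
which implies \eqref{scale}.
\end{proof}

We now give the virial identity for a radial profile $U=U_b$. We take $U=Q_b$ here, and add a small compactly supported tail in Section \ref{law}. Let
\[
\te=V-U,\qquad\tE=\EE(\te),\qquad\VV=\tfrac12(U,i\Lambda U)+(\te,i\Lambda U).
\]
Since $i\Lambda$ is symmetric, $\VV_s=(V_s,i\Lambda U)+b_s(\te,i\Lambda\partial_bU)$. By scaling, $(S_b(V),\Lambda V)=2E(V)$, and so
\[
-(S_b(V),\Lambda U)=-2E(V)+(S_b(U),\Lambda\te)+(S_b(V)-S_b(U),\Lambda\te).
\]
In the last pairing, the linear part of $S_b$ contributes $\|\nabla\te\|_2^2$, and $|\te|^2\te$ contributes $-\frac12\|\te\|_4^4$. The remaining terms contain a factor $U$. The resulting formula extends to $\te\in H^1$ by density. Replacing $U$ by $Q$ in the quadratic terms and integrating by parts, we see that this pairing equals $H(\te)+o(1)\tE$. Hence
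\begin{equation}\label{identity}
\VV_s=-2E(V)+H(\te)+(S_b(U),\Lambda\te)+\mathcal R+o(1)\tE,
\end{equation}
where
\begin{align*}
\mathcal R={}&b_s(\te,i\Lambda\partial_bU)+m_1(\Lambda\te,i\Lambda U)-m_2(\te,\Lambda U)\\
&+m_3\cdot(\nabla\te,i\Lambda U)-m_4\cdot(y\te,\Lambda U)-(\mathcal F,\Lambda U).
\end{align*}

\begin{lem}[Local virial estimate]
We have
\begin{gather}
b_s\ge c\lambda^2\big(\KK+E(u)_-\big)-C_*\lambda^2G-\Gamma^{1-4\eta},\label{lv}\\
|b_s|+|(\epsilon,Q_b)|\lesssim\EE+|E(V)|+\Gamma^{1-3\eta}+C_*\lambda^2D.\label{bs}
\end{gather}
\end{lem}

\begin{proof}
Take $U=Q_b$. Then $\VV=\VV_0(b):=\frac12(Q_b,i\Lambda Q_b)$, and $\partial_b\VV_0=\frac14\|yQ\|_2^2+o(1)$. The terms of $\mathcal R$ containing $m_1$ and $m_2$ vanish by \eqref{orth}. By \eqref{mod} and Proposition \ref{profiles},
\[
\big(\tfrac14\|yQ\|_2^2+o(1)\big)b_s=-2E(V)+H(\epsilon)+o(1)\EE+O(\Gamma^{1-3\eta})+O_*(\lambda^2D).
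\]
Expand $E(V)$ around $Q_b$, using $E'(Q_b)=\Psi_b-Q_b+ib\Lambda Q_b$. This gives $|(\epsilon,Q_b)|\lesssim\EE+|E(V)|+\Gamma^{1-3\eta}$, and \eqref{bs} follows.

By \eqref{spectral} and \eqref{orth}, $H(\epsilon)\ge c\,\EE-o(1)|E(V)|-\Gamma$. Therefore
\[
b_s\ge c\big(\EE+E(V)_-\big)-CE(V)_+-\Gamma^{1-4\eta}-C_*\lambda^2D .
\]
The function $z\mapsto cz_--Cz_+$ is decreasing and superadditive. Inserting \eqref{energy} gives \eqref{lv}.
\end{proof}

We can now write the system announced in the introduction. Put $\hat\nu=e^{-C_1b}w(x(t))^2/\tl$, with $C_1$ a large universal constant. Then $\hat\nu/\nu\in[\frac12,2]$.

\begin{lem}\label{system}
We have
\begin{align}
p'&\ge\tfrac34p^2+cE(u)_--C_*G,\label{R1}\\
(\log\hat\nu)'&\le p+\tfrac14|p|+C_*\lambda G.\label{R2}
\end{align}
On an interval of admissible times, let $\mathcal I=1+\int\lambda(G+p^2)\,d\theta$, and let $[\sigma]$ be the increment of $\sigma$. Then
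\begin{equation}\label{R3}
\int\KK\,dt\lesssim_*\mathcal I,\qquad c_*\int\nu\,d\theta-C_*\mathcal I\le[\sigma]\le C_*\int\nu\,d\theta+C_*\mathcal I .
\end{equation}
\end{lem}

\begin{proof}
We have $\tl^2p'=b_s-b(\log\tl)_s$. Insert \eqref{lv} and \eqref{scale}. The term $|b|\EE$ is absorbed by $c\lambda^2\KK$, and $\Gamma^{1-4\eta}\le b^2/8$. This proves \eqref{R1}.

By \eqref{mod},
\begin{equation}\label{pos}
|x_s|\lesssim\lambda^2\sqrt\KK+C_*\lambda^3D .
\end{equation}
Since $\log w$ is Lipschitz, $|(\log w(x(t)))_s|\le\lambda^2\KK+C_*\lambda^2D$. Add \eqref{scale}, and absorb the multiples of $\lambda^2\KK$ by $C_1$ times \eqref{lv}. This proves \eqref{R2}.

Integrating \eqref{lv}, and using $b^2ds=\tl p^2d\theta$, gives the first bound in \eqref{R3}. The second then follows from \eqref{clock}.
\end{proof}

\section{Proof of the bootstrap lemma and entrance into the bootstrap regime}\label{trap}

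\begin{proof}[Proof of Lemma \ref{boot}]
Write $p_1=p(t_1)$, $\nu_1=\nu(t_1)$ and $\varrho=p/p_1$. For a small $\varepsilon_*>0$ we make the bootstrap assumption
\begin{equation}\label{ba}
G\le\varepsilon_*p^2 .
\end{equation}
Since $|p|\lesssim L$, it implies $E(u)\le\frac12\alpha^*L^2$. So admissibility persists as long as \eqref{ba} does.

By \eqref{R1} and \eqref{R2},
\[
p'\ge\tfrac58p^2,\qquad(\log\hat\nu)'\le\tfrac32p\le\tfrac{12}5(\log p)'.
\]
Thus $\nu\le4\nu_1\varrho^{12/5}$ and $d\theta\le\frac85p^{-2}dp$. As $\lambda p\le1$, we get on $[t_1,t]$
\[
\int\nu\,d\theta\lesssim\frac{\nu_1}{p_1}\varrho^{7/5},\qquad\mathcal I\lesssim1+\log\varrho .
\]
By \eqref{R3} and \eqref{envelope},
\[
G\lesssim_*\Big(R+\frac{\nu_1}{Rp_1}+\nu_1^{1/4}\Big)\varrho^{7/5}.
\]
By \eqref{entry}, we have $R\le K_*^{-2}p_1^2$, $\nu_1/(Rp_1)\le K_*^{-3}p_1^2$ and $\nu_1^{1/4}\le p_1^{5/4}\le K_*^{-3/4}p_1^2$. Hence
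\[
G\lesssim_*K_*^{-3/4}p_1^2\varrho^{7/5}.
\]
For $K_*$ large, this verifies \eqref{ba} at $t_1$ and improves it afterwards.
\end{proof}

\begin{proof}[Proof of Proposition \ref{enters}]
Suppose that the proposition is false.

\subsubsection*{Step 1: the collapse is slow}
Let $R$ be large and satisfy \eqref{envelope}. Consider the open set
\[
\mathcal U=\{t\in(t_0,T):\ \sigma(t)<2R^2,\ \alpha^*L(t)^2>4R\}.
\]
It consists of admissible times, and $\lambda\lesssim R^{-1/2}$ there. We claim that
\begin{equation}\label{slow}
\nu\lesssim_*R^{5/2},\qquad|p|\lesssim_*R^{1/2}\qquad\text{on }\mathcal U .
\end{equation}

For large $R$, each component of $\mathcal U$ starts at a time when $\alpha^*L^2=4R$. At that time $|p|+\nu\lesssim_*R^{1/2}$. We follow the component as long as $\nu\le R^3$, so that $G\le6R$. By \eqref{R1}, $p$ increases whenever $p\le-C_*R^{1/2}$. Since \eqref{entry} never holds, we conclude that
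\[
|p|\lesssim_*R^{1/2}+(\nu/R)^{1/3}.
\]

Consider a subinterval on which $\hat\nu\ge R^{5/2}$, with equality at its left end. On it,
\[
|p|+\lambda(G+p^2)\lesssim_*(\nu/R)^{1/3},
\]
and the right side is much smaller than $\nu$. So \eqref{R3} and $\sigma<2R^2$ give $\int\nu\,d\theta\lesssim_*R^2$. On the other hand, \eqref{R2} gives $(\hat\nu^{2/3})'\lesssim_*R^{-1/3}\nu$. Integrating, we find $\hat\nu^{2/3}\lesssim_*R^{5/3}$. This improves $\nu\le R^3$ and proves \eqref{slow}.

\subsubsection*{Step 2: the clock is unbounded}
Suppose that $\sigma$ is bounded on $[0,T)$. Then so is the energy, by Lemma \ref{local}. For large $R$, \eqref{envelope} holds and $\mathcal U$ contains an interval $(t_2,T)$. By \eqref{slow} and \eqref{R3}, the quantities $\nu$ and $\int_{t_2}^T\KK\,dt$ are bounded. By \eqref{pos}, $x(t)$ is bounded. Then $\nu=w(x(t))^2/\lambda\to\infty$, which is a contradiction.

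\subsubsection*{Step 3: a negative excursion}
Let $K$ be large. Choose a large $R$ from Lemma \ref{BM}, with $|E(u)-\beta(\sigma)|\le R$ on $[0,T)$. Then \eqref{envelope} holds. By Step 2,
\[
I=\{t:\ R^2<\sigma(t)<2R^2\}
\]
is an interval in $(t_0,T)$ on which $[\sigma]=R^2$ and $E(u)\le-(K-1)R$. The Gagliardo--Nirenberg inequality gives $E(u)\ge-C_*L^2$. So $I\subset\mathcal U$ for large $K$.

On $I$, \eqref{R1} and \eqref{slow} give $p'\ge cKR$ and $|p|\lesssim_*R^{1/2}$. The length of $I$ in the time $\theta$ is therefore $O_*(K^{-1}R^{-1/2})$. By \eqref{R3} and \eqref{slow},
\[
R^2=[\sigma]\lesssim_*1+R^{5/2}\cdot K^{-1}R^{-1/2}=1+R^2/K .
\]
The constant is independent of $K$ and $R$. Taking $K$ large, and then $R$ large, gives a contradiction.
\end{proof}

\section{The log-log law and proof of the main theorem}\label{law}

By Proposition \ref{enters}, the conclusions of Lemma \ref{boot} hold on some interval $[t_1,T)$. In particular $b>0$ there. Since $|\lambda_s/\lambda|\le1$ and $\lambda\to0$, we have $s\to\infty$ as $t\uparrow T$. All estimates below are for large $s$.

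\subsection*{Step 1: a lower bound for $b$}
Lemma \ref{boot} gives
\[
\int\frac{\lambda^2G}{b}\,ds\lesssim_*\int p^{2/5}d\theta\lesssim\int p^{-8/5}dp<\infty .
\]
By \eqref{lv}, $(\log b)_s\ge-b^{-1}e^{-2/b}-g$ with $g$ integrable. When $b\le\frac32(\log s)^{-1}$, the first term is bounded by the integrable function $s^{-4/3}\log s$.

So $b$ cannot stay below $\frac32(\log s)^{-1}$ forever. Nor can it, at a late time, fall from that level to $(\log s)^{-1}$. Hence
\begin{equation}\label{blow}
b\ge(\log s)^{-1}.
\end{equation}

We have $\lambda^2G\lesssim_*\lambda^2p^{7/5}\lesssim b\lambda^{3/5}$. Thus \eqref{scale} and \eqref{lv} give $(\log\tl-C_1b)_s\le-b/2$, and so $\lambda\le e^{-\sqrt s}$. Put $A=e^{a/b}$. By \eqref{blow}, $A\le s^a$ and $\Gamma\ge s^{-4}$. All errors involving $\lambda^2G$ or $\mathcal F$ are therefore $O(\Gamma^{10})$, even after multiplication by a fixed power of $A$. We omit them from now on.

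\subsection*{Step 2: the refined virial estimate}
Let $\chi_A=\chi(\cdot/A)$ and $\tz=\chi_A\zeta_b$. We apply \eqref{identity} with $U=Q_b+\tz$, and set $\DD=\tE+E(V)_-$. We claim that
\begin{equation}\label{refined}
\VV_s\ge c(\DD+\Gamma)-C\int_{A\le|y|\le2A}|\epsilon|^2 .
\end{equation}

Recall that $\Gamma^{-a/4}\le A\le\Gamma^{-a/3}$. By \eqref{z1}, $\EE\le2\tE+\Gamma^{1-3\eta}$. Since $\tz$ is radial, $\EE_o\le\tE$. So \eqref{energy} and \eqref{bs} give
\begin{equation}\label{aux}
E(V)_+\le o(1)\tE,\qquad|b_s|+|(\epsilon,Q_b)|\lesssim\DD+\Gamma^{1-3\eta}.
\end{equation}
By \eqref{z2}, $\te$ satisfies \eqref{orth} up to errors $O(\Gamma^{1/2+1/25})$. Hence \eqref{spectral} gives
\[
H(\te)\ge c\tE-o(1)(\DD+\Gamma).
\]

In $\mathcal R$, the coefficients of $m_1$ and $m_2$ are $O(\Gamma^{1/2+1/25}+\Gamma^{1/3}\tE^{1/2})$. The coefficients of $b_s,m_3,m_4$ are $O(\tE^{1/2})$. By \eqref{mod} and \eqref{aux}, $|\mathcal R|\le o(1)(\DD+\Gamma)$.

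It remains to estimate $(S_b(U),\Lambda\te)$. With $h=y\cdot\nabla\chi_A\le0$, we have
\[
S_b(U)=-\Phi-\big(|U|^2U-|Q_b|^2Q_b\big),\qquad\Phi=ibh\zeta_b+2\nabla\chi_A\cdot\nabla\zeta_b+\zeta_b\Delta\chi_A .
\]
By \eqref{z1} and \eqref{z2}, the cubic terms contribute $O(\Gamma^{1/2+1/25}\tE^{1/2})$. On the support of $h$ we have $ib\Lambda\zeta_b=\zeta_b-\Delta\zeta_b$. Integrating by parts and using \eqref{z1},
\[
-(\Phi,\Lambda\te)=\big(h\zeta_b+ib(y\cdot\nabla h)\zeta_b,\ \epsilon-\chi_A\zeta_b\big)+O\big(A^{-1/2}\Gamma^{1/2-\eta}\tE^{1/2}\big).
\]

Outside the support of $\Psi_b$, the flux $\Im(\bar\zeta_b\,y\cdot\nabla\zeta_b)+\frac b2|y|^2|\zeta_b|^2$ is constant, and its value at infinity is $b\Gamma/2$. By \eqref{z1}, it follows that $|y|^2|\zeta_b|^2=(1+o(1))\Gamma$ for $|y|\ge A$. The main term above is therefore at least
\[
\int|h|\chi_A|\zeta_b|^2-C\Gamma^{1/2}\|\epsilon\|_{L^2(A\le|y|\le2A)}\ge c\Gamma-C\int_{A\le|y|\le2A}|\epsilon|^2 .
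\]
This proves \eqref{refined}.

\subsection*{Step 3: the mass flux}
Let $\vartheta$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac72,\infty)$, with $d\vartheta/dz\le-c$ on $[\frac34,3]$. Set
\[
\mathcal M=\int\vartheta(z)|V|^2\,dy,\qquad z=\frac{\lambda|y|}{\tl A}.
\]
By \eqref{scale} and \eqref{lv},
\[
(\log(\tl A))_s=(\log\tl)_s-ab_s/b^2\le-b/2 .
\]
We have $V=\epsilon$ on the support of $\vartheta_z$. So \eqref{Veq} gives
\[
\mathcal M_s\le-\frac b2\int z|\vartheta_z||\epsilon|^2+\frac CA\int|\vartheta_z|\,|\epsilon|\big(|\nabla\epsilon|+|m_3||\epsilon|\big).
\]
Apply Cauchy--Schwarz and \eqref{mod}. Since $\EE/(bA^2)\le o(1)\,b(\tE+\Gamma)$, we obtain
\begin{equation}\label{flux}
\mathcal M_s\le-cb\int_{A\le|y|\le2A}|\epsilon|^2+o(1)\,b(\DD+\Gamma).
\end{equation}

\subsection*{Step 4: a Lyapunov functional}
By \eqref{orth}, $\VV=\VV_0(b)+\VV_1$, where
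\[
\VV_1=\tfrac12(\tz,i\Lambda\tz)+(\te,i\Lambda\tz)=O(\Gamma^{1/3}).
\]
For a small universal $\delta_0$, fixed before $\delta$, define
\[
\JJ=\mathcal M-M(Q)-\delta_0\Big(\int_0^b\tau\,\partial_b\VV_0(\tau)\,d\tau+b\VV_1\Big).
\]
Then $\JJ$ is bounded, and $\JJ_s=\mathcal M_s-\delta_0(b\VV_s+b_s\VV_1)$. By \eqref{refined}, \eqref{flux} and \eqref{aux},
\begin{equation}\label{lyap}
\JJ_s\le-cb(\DD+\Gamma).
\end{equation}
Moreover $\mathcal M=M(Q_b)+2(\epsilon,Q_b)+\int\vartheta|\epsilon|^2$, and $M(Q_b)-M(Q)\sim b^2$. Using \eqref{aux} once more,
\begin{equation}\label{size}
cb^2-CA^3\DD\le\JJ\le Cb^2+CA^3\DD .
\end{equation}

\subsection*{Step 5: an upper bound for $b$}
We first show that $\JJ(s)\le C_2(\log s)^{-2}$ for a universal $C_2$. Suppose not. By monotonicity, $\JJ>C_2(\log s)^{-2}$ on $[s/2,s]$. If $C_2$ is large, \eqref{size} shows that at each point of this interval either $b\ge8/\log s$ or $A^3\DD\ge(\log s)^{-2}$. In both cases \eqref{blow} and \eqref{lyap} give $\JJ_s\le-s^{-2/3}$. This contradicts the boundedness of $\JJ$.

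Now let $b_1=b(s)$. By \eqref{lv}, we have $b\ge b_1/2$ on $[s,s+e^{1/b_1}]$. On this interval $A\le e^{2a/b_1}$, and \eqref{lyap} gives $\int\DD\lesssim1/b_1$. So at some time $s'$ in it, $A^3\DD\le o(1)b_1^2$. By \eqref{size},
\[
b_1^2\lesssim\JJ(s')\le\JJ(s)\lesssim(\log s)^{-2}.
\]
Together with \eqref{blow}, this proves
\begin{equation}\label{bsim}
b\sim(\log s)^{-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{lv}, $\int_s^{s'}\EE\lesssim b(s')+\int_s^{s'}b^2$. Hence \eqref{scale} gives
\[
\tfrac12\int_s^{s'}b-C\le\log\frac{\lambda(s)}{\lambda(s')}\le2\int_s^{s'}b+C .
\]
With \eqref{bsim}, we obtain
\[
T-t=\int_s^\infty\lambda^2\,ds'\sim\lambda(s)^2\log s,\qquad\log\frac1\lambda\sim\frac s{\log s}.
\]
Thus $\log|\log(T-t)|\sim\log s$, and the rate in Definition \ref{loglog} follows. Since $|x_s|\le\lambda\le e^{-\sqrt s}$, the point $x(t)$ converges.

It remains to prove convergence to $Q$. We have $\int_s^{s+1}\EE\to0$. By \eqref{Veq}, the pairing of $\epsilon$ with any test function is Lipschitz in $s$. Therefore $\epsilon\rightharpoonup0$ in $H^1$, and $\epsilon\to0$ in $L^2_{loc}$. Since $b\to0$ and $E(Q)=0$, it follows that $E(V)-E(\epsilon)\to0$. Also $E(\epsilon)\ge\frac14\|\nabla\epsilon\|_2^2$, because $\epsilon$ is small in $L^2$. Inserting these facts into \eqref{energy}, we get
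\[
\|\nabla\epsilon\|_2^2+|\xi|^2+\lambda^2X\to0 .
\]
Finally $u-v\to0$ in $H^1$. Hence $e^{-i\gamma}\lambda u(t,x(t)+\lambda\,\cdot)\to Q$ in $\dot H^1\cap L^2_{loc}$.
\end{proof}

\end{document}
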